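\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{question}[lemma]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\al}{\alpha}
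\newcommand{\om}{\omega}
\newcommand{\vphi}{\varphi}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\otalg}{\otimes_{\mathrm{alg}}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}_{\R}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Sp}{\operatorname{Sp}}

\begin{document}

\begin{center}
{\LARGE\bf Spectral gap at infinity and the real rank\vspace{0.5ex}\\ of lattice von Neumann algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that if the von Neumann algebra of a lattice in a semisimple Lie group $G$ embeds into the von Neumann algebra of a discrete subgroup of a semisimple Lie group $H$, then the real rank of $G$ is at most the real rank of $H$. The same holds for embeddings into group measure space algebras. In particular, the II$_1$ factors $L(\PSL_n(\Z))$, $n \geq 2$, are pairwise nonisomorphic, and none of them embeds into an earlier one. We also prove that these factors are prime, as are the crossed products of all ergodic probability measure preserving actions of lattices in center free simple Lie groups. The proofs use weak containment of bimodules to locate central vectors along the walls of the Weyl chamber at infinity.
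\end{abstract}

\section{Introduction and main results}

A countable group $\Gamma$ gives rise to the \emph{group von Neumann algebra} $L(\Gamma)$, and a probability measure preserving (pmp) action $\Gamma \actson Y$ gives rise to the crossed product $L^\infty(Y) \rtimes \Gamma$. When $\Gamma$ is a lattice in a semisimple Lie group $G$, one would like to know what these algebras remember of $G$. This is the lattice case of Connes' rigidity problem \cite[Appendix V.B]{Con94}. The first invariant to look for is the real rank $\rk G$, and the classical test is to tell apart the II$_1$ factors $L(\PSL_n(\Z))$.

Rank one can be separated from higher rank. Connes and Jones \cite{CJ85} used property~(T) to show that $L(\PSL_n(\Z))$, $n \geq 3$, does not embed into a free group factor. Cowling and Haagerup \cite{CH89} distinguished the factors of lattices in the groups $\Sp(n,1)$. Ozawa's solidity theorem \cite{Oza04} and the work of Ozawa and Popa \cite{OP04} make it possible to count the factors in a product of hyperbolic groups. None of these results distinguishes two simple groups of higher rank. An approach through Fourier multipliers on noncommutative $L^p$-spaces was developed in \cite{LS11,PRS22}. Boutonnet and Houdayer recovered the rank from the inclusion $L(\Gamma) \subset L^\infty(G/P) \rtimes \Gamma$, where $P$ is a minimal parabolic subgroup (see \cite{Hou22,BH23}, and \cite{HL26} for a C$^*$-algebraic analogue). For free ergodic pmp actions, Zimmer's theorem \cite{Zim80} recovers the rank from the inclusion $L^\infty(Y) \subset L^\infty(Y) \rtimes \Gamma$.

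Our first main result recovers the rank from the von Neumann algebra alone. It says more precisely that the rank cannot decrease under an embedding. The embedding may have infinite index, the target group need not be a lattice, and its action is arbitrary. All semisimple Lie groups in this paper are connected and have finite center.

\begin{letterthm}\label{thm.rank}
Let $G$ and $H$ be semisimple Lie groups, $\Gamma < G$ a lattice and $\Lambda < H$ a discrete subgroup. Let $\Lambda \actson Y$ be any pmp action, where $Y$ may be a point. If for some $k \geq 1$ there is a nonzero normal $*$-homomorphism
$$L(\Gamma) \to M_k(\C) \ot (L^\infty(Y) \rtimes \Lambda) \; ,$$
then $\rk G \leq \rk H$.
\end{letterthm}

The following consequences are immediate.

\begin{lettercor}\label{cor.psl}
\begin{enumerate}
\item If $2 \leq n < m$, then $L(\PSL_m(\Z))$ does not embed into any amplification $L(\PSL_n(\Z))^t$, $0 < t < \infty$. In particular, the II$_1$ factors $L(\PSL_n(\Z))$, $n \geq 2$, are pairwise not stably isomorphic.
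\item Let $\Gamma < G$ and $\Lambda < H$ be lattices in semisimple Lie groups. If $L(\Gamma) \cong L(\Lambda)$, or if $L^\infty(X) \rtimes \Gamma \cong L^\infty(Y) \rtimes \Lambda$ for some pmp actions, then $\rk G = \rk H$.
\end{enumerate}
\end{lettercor}

Our second main result is about tensor products. A II$_1$ factor is \emph{prime} if it is not a tensor product of two II$_1$ factors. Primeness was proven for free group factors in \cite{Ge98}, for hyperbolic groups and their actions in \cite{Oza04,Oza06}, and for irreducible lattices in products of rank one groups in \cite{DHI19}. These results leave out $L(\PSL_n(\Z))$, $n \geq 3$. For orbit equivalence relations, the analogue of the next theorem is due to Zimmer \cite{Zim83}.

\begin{letterthm}\label{thm.prime}
Let $\Gamma$ be a lattice in a noncompact connected simple Lie group with trivial center. Then $L(\Gamma)$ is prime. More generally, $L^\infty(Y) \rtimes \Gamma$ is a prime II$_1$ factor for every ergodic pmp action $\Gamma \actson Y$.
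\end{letterthm}

The method also applies to subalgebras that do not come from groups. When $\rk H = 1$, the last statement of the following theorem is Ozawa's solidity theorem \cite{Oza04}.

\begin{letterthm}\label{thm.solid}
Let $\Lambda$ be a discrete subgroup of a semisimple Lie group $H$ and let $\Lambda \actson Y$ be a pmp action. Put $M = L^\infty(Y) \rtimes \Lambda$ and let $p \in M$ be a nonzero projection. If $Q_1,\ldots,Q_m \subset pMp$ are pairwise commuting unital von Neumann subalgebras without amenable direct summand, then $m \leq \rk H$. If $Y$ is a point and $m = \rk H$, then $(Q_1 \vee \cdots \vee Q_m)' \cap pMp$ is atomic.
\end{letterthm}

We know of no earlier proof of these results for simple Lie groups of higher rank. Note that Theorems \ref{thm.rank} and \ref{thm.solid} concern arbitrary subalgebras, so that they would not follow from a classification of the isomorphisms between lattice factors.

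Our use of spectral gap resembles the method of Marrakchi and Vaes \cite{MV22}. They locate the almost central elements of a crossed product by a locally compact group, where Fourier coefficients do not exist. To do so, they attach a bimodule to each region of the group. Mass in a forbidden region would give a weak containment of bimodules, which a spectral gap inequality rules out. We work with regions at infinity of $\Lambda$. Consider a sequence of unitaries in $L(\Lambda)$ whose Fourier coefficients all tend to zero. Its limit generates a bimodule, which can be cut according to the set of simple roots of $H$ that tend to infinity on the Cartan projection. We use spectral gap to expel the mass from one region after another, each time making one more root tend to infinity. The group $G$ lets us do this $\rk G$ times, while $H$ has only $\rk H$ simple roots.

On the region where all roots tend to infinity, the bimodule is weakly contained in the coarse bimodule. This is the mechanism of \cite{Oza04}, and such regions at infinity of higher rank groups were studied in \cite{BIP21}. On the other regions, this weak containment can fail. Our main new ingredient is Proposition \ref{prop.main}, which covers all regions. It bounds the mass near a wall by an operator $W^* V$, where $V$ is a left module map and $W$ is a right module map into one and the same weakly coarse bimodule. On central vectors, $W^*V$ then gives a matrix coefficient of the conjugation representation, to which the Mautner phenomenon applies.

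We also borrow several technical devices. The use of local reflexivity comes from \cite{Oza04}. Cutting by projections in a bidual and passing to normal parts goes back to \cite{BC15,DKP23}. Working relative to an auxiliary tensor factor is as in \cite{PV14}.

\section{Proof of Theorem \ref{thm.rank}}\label{sec.rank}

Fix a semisimple Lie group $H$, a discrete subgroup $\Lambda < H$ and a pmp action $\Lambda \actson Y$. Write $B = L^\infty(Y)$ and $M = B \rtimes \Lambda$, with canonical unitaries $(u_t)_{t \in \Lambda}$. Let $\lambda$ be the left regular representation of $H$ and let $\om$ be a free ultrafilter on $\N$.

Take a Cartan decomposition $H = K \exp(\fa^+) K$, where $\fa^+ \subset \fa$ is the closed Weyl chamber, and denote by $\kappa : H \to \fa^+$ the Cartan projection. Let $\Delta$ be the set of simple restricted roots, so that $|\Delta| = \rk H$. For $\al \in \Delta$ and $h \in H$, we write $\al(h) = \al(\kappa(h)) \geq 0$. By \cite[Proposition 5.1]{Ben96},
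\begin{equation}\label{eq.lipschitz}
\sup_{h \in H} \| \kappa(s h s') - \kappa(h) \| < \infty \quad\text{for all $s,s' \in H$.}
\end{equation}
For $\Theta \subset \Delta$ and $R,T > 0$, we put
\begin{align*}
C(\Theta,R) &= \{ h \in H \mid \al(h) \leq R \;\text{for all}\; \al \in \Delta \setminus \Theta \} \; ,\\
C(\Theta,R,T) &= \{ h \in C(\Theta,R) \mid \al(h) > T \;\text{for all}\; \al \in \Theta \} \; .
\end{align*}

The first lemma contains all the geometry of $H$ that we need. Far out in $C(\Theta,R)$, it provides an almost right invariant field of vectors and an almost left equivariant field of vectors, with a definite overlap between the two.

\begin{lemma}\label{lem.geometry}
Let $\Theta \subset \Delta$. There are constants $c_R > 0$ and maps $\sigma_n, \eta_n : H \to L^2(H)$, $n \geq 1$, whose values are nonnegative unit vectors, such that the following holds for all $R > 0$ and $s \in H$.
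\begin{enumerate}
\item For all $n$ and all $h \in C(\Theta,R)$, we have $\langle \eta_n(h),\sigma_n(h) \rangle \geq c_R$.
\item For all $n$, we have $\displaystyle \lim_{T \to \infty} \; \sup_{h \in C(\Theta,R,T)} \|\sigma_n(hs) - \sigma_n(h)\| = 0$.
\item We have $\displaystyle \lim_{n \to \infty} \; \lim_{T \to \infty} \; \sup_{h \in C(\Theta,R,T)} \|\eta_n(sh) - \lambda(s) \eta_n(h)\| = 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\varpi_\al)_{\al \in \Delta}$ be the basis of $\fa$ dual to $\Delta$. Put $A_\Theta = \exp(\operatorname{span}\{\varpi_\al \mid \al \in \Theta\})$. Let $Z_\Theta$ be the centralizer of $A_\Theta$ in $H$, with Lie algebra $\mathfrak{z}$, and put $K_\Theta = K \cap Z_\Theta$. Let $\fu^+$, resp.\ $\fu^-$, be the sum of the root spaces of the positive, resp.\ negative, roots that do not vanish on $\log A_\Theta$. Put $U^\pm = \exp \fu^\pm$.

We use the following standard facts \cite[Section VII.7]{Kna02}. The Lie algebra of $H$ is $\fu^- \oplus \mathfrak{z} \oplus \fu^+$. The normalizer of $\fu^\pm$ is the parabolic subgroup $P^\pm = Z_\Theta \ltimes U^\pm$, and $K \cap P^\pm = K_\Theta$. Multiplication $U^- \times Z_\Theta \times U^+ \to H$ is a homeomorphism onto an open set. We consider the closed subgroup
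$$S = (K_\Theta \times A_\Theta) \ltimes U^+ \; .$$

For a sequence $a_i \in A_\Theta$, write $a_i \to +\infty$ if $\al(\log a_i) \to +\infty$ for all $\al \in \Theta$. In that case, $\Ad a_i^{-1} \to 0$ on $\fu^+$ and $\Ad a_i \to 0$ on $\fu^-$. We claim that
\begin{equation}\label{eq.parabolic}
\text{if $a_i \to +\infty$, $q_i \to q$ in $H$ and $a_i^{\mp 1} q_i a_i^{\pm 1}$ is bounded, then $q \in P^\pm$.}
\end{equation}
By symmetry, it suffices to consider the upper signs. For $X \in \fu^+$, we have $(\Ad q_i) X = (\Ad a_i) X_i$, where $X_i = \Ad(a_i^{-1} q_i a_i) (\Ad a_i^{-1}) X \to 0$. So the component of $(\Ad q_i) X$ in $\fu^- \oplus \mathfrak{z}$ tends to zero. Hence $q$ normalizes $\fu^+$, which proves \eqref{eq.parabolic}.

Fix a strictly positive unit vector $\vphi_0 \in L^2(H)$ that is invariant under $\lambda(K)$. Let $\nu_n$ be the uniform probability measure on the box $\{ \exp(\sum_{\al \in \Theta} t_\al \varpi_\al) \mid n \leq t_\al \leq 2n \} \subset A_\Theta$. Define nonnegative unit vectors $\vphi_n \in L^2(H)$ by
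$$\vphi_n(h)^2 = \int \vphi_0(a^{-1} h)^2 \, d\nu_n(a) \; .$$
They are $K_\Theta$-invariant. The boxes form a F{\o}lner sequence in $A_\Theta$. For $u$ in a compact subset of $U^+$ and $a$ in the $n$-th box, $a^{-1} u a$ tends to $e$ uniformly as $n \to \infty$. So the functions $\vphi_n^2 \in L^1(H)$ are asymptotically invariant under $A_\Theta$ and under $U^+$, uniformly on compact sets. Since $|b-b'|^2 \leq |b^2 - b'^2|$ for $b,b' \geq 0$, we get
\begin{equation}\label{eq.invariant}
\|\lambda(q) \vphi_n - \vphi_n\| \to 0 \quad\text{uniformly for $q$ in compact subsets of $S$.}
\end{equation}
If $l \in \exp \fa$, then $l$ commutes with $A_\Theta$, and the Cauchy-Schwarz inequality in $L^2(\nu_n)$ gives
\begin{equation}\label{eq.overlap}
\langle \lambda(l) \vphi_n, \vphi_n \rangle \geq \int \langle \lambda(la) \vphi_0 , \lambda(a) \vphi_0 \rangle \, d\nu_n(a) = \langle \lambda(l) \vphi_0 , \vphi_0 \rangle > 0 \; .
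\end{equation}

For every $h \in H$, choose a decomposition $h = k(h) \, l(h) \, a(h) \, k'(h)$ with $k(h),k'(h) \in K$ and
$$l(h) = \exp\Bigl(\sum_{\al \notin \Theta} \al(h) \varpi_\al\Bigr) \; , \quad a(h) = \exp\Bigl(\sum_{\al \in \Theta} \al(h) \varpi_\al \Bigr) \; .$$
Put $y(h) = k(h) l(h)$ and define
$$\sigma_n(h) = \lambda(k(h)) \vphi_n \quad\text{and}\quad \eta_n(h) = \lambda(y(h)) \vphi_n \; .$$
For $h \in C(\Theta,R)$, the element $l(h)$ stays in a compact set. So point~1 follows from \eqref{eq.overlap}.

For the other two points, take any sequence $h_i \in C(\Theta,R,i)$ and put $a_i = a(h_i)$. Then $a_i \to +\infty$.

To prove 2, consider
$$q_i = k(h_i s)^{-1} k(h_i) = \exp(\kappa(h_i s)) \; k'(h_i s) \, s^{-1} \, k'(h_i)^{-1} \, \exp(-\kappa(h_i)) \; .$$
By \eqref{eq.lipschitz}, the sequence $a_i^{-1} q_i a_i$ is bounded. By \eqref{eq.parabolic}, all limit points of $q_i \in K$ belong to $K \cap P^+ = K_\Theta$. Therefore, $\|\sigma_n(h_i s) - \sigma_n(h_i)\| = \|\vphi_n - \lambda(q_i)\vphi_n\| \to 0$ as $i \to \infty$.

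To prove 3, consider instead $q_i = y(s h_i)^{-1} s \, y(h_i)$. By \eqref{eq.lipschitz}, these elements belong to a compact set $\Omega$ that depends only on $s$ and $R$. Comparing the two decompositions of $s h_i$, we find
$$q_i = b_i \, a_i m_i a_i^{-1} \quad\text{with}\quad m_i = k'(s h_i) k'(h_i)^{-1} \in K \;\;\text{and}\;\; b_i = a(s h_i) a_i^{-1} \in A_\Theta \; ,$$
and $b_i$ is bounded by \eqref{eq.lipschitz}. Let $q$ be a limit point of $q_i$. Pass to a subsequence such that $q_i \to q$, $b_i \to b$ and $m_i \to m$. Since $a_i m_i a_i^{-1}$ is bounded, \eqref{eq.parabolic} gives $m \in K \cap P^- = K_\Theta$. For large $i$, we can thus write $m_i = u_i^- z_i u_i^+$, where $u_i^\pm \in U^\pm$ tend to $e$ and $z_i \in Z_\Theta$ tends to $m$. Then
$$q_i = b_i \, (a_i u_i^- a_i^{-1}) \, z_i \, (a_i u_i^+ a_i^{-1}) \; .$$
The first three factors tend to $b$, $e$ and $m$. So the last one converges in the closed group $U^+$, and $q \in S$. It follows that
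$$\limsup_{i \to \infty} \|\eta_n(s h_i) - \lambda(s) \eta_n(h_i)\| = \limsup_{i \to \infty} \|\vphi_n - \lambda(q_i)\vphi_n\| \leq \sup_{q \in \Omega \cap S} \|\vphi_n - \lambda(q) \vphi_n\| \; .$$
The right hand side does not depend on the sequence $h_i$, and it tends to zero by \eqref{eq.invariant}.
\end{proof}

Let $N$ be any tracial von Neumann algebra, not necessarily separable, and put $\cM = N \ovt M$. For $E \subset H$, denote by $\Pi_E$ the orthogonal projection of $L^2(\cM)$ onto $\bigoplus_{t \in E \cap \Lambda} L^2(N \ovt B) u_t$. For an integer $j \geq 0$ and $R > 0$, put
$$\Lambda(j,R) = \bigl\{ t \in \Lambda \bigm| \text{fewer than $j$ roots $\al \in \Delta$ satisfy $\al(t) > R$} \bigr\} \quad\text{and}\quad \Pi_{j,R} = \Pi_{\Lambda(j,R)} \; .$$
These sets increase with $R$.

\begin{definition}
Let $p \in \cM$ be a nonzero projection. A sequence $x_i \in \cU(p \cM p)$ is \emph{$j$-divergent} if $\|\Pi_{j,R}(x_i)\|_2 \to 0$ for every $R > 0$.
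\end{definition}

Every sequence is $0$-divergent. The sets $\Lambda(1,R)$ are finite, so a sequence is $1$-divergent exactly when all its Fourier coefficients tend to zero in $\|\cdot\|_2$. Since $\Lambda(j,R) = \Lambda$ for $j > |\Delta|$, we have that
\begin{equation}\label{eq.bound}
\text{a $j$-divergent sequence can only exist if $j \leq \rk H$.}
\end{equation}

Bimodules over von Neumann algebras are always assumed to be normal. A bimodule over a C$^*$-algebra is just a Hilbert space with commuting left and right representations. In both cases, we write $\pi_\cK(a \ot b\op)\xi = a \xi b$. The coarse $\cM$-bimodule relative to $N$ is
$$\cC = L^2(N) \ot L^2(M) \ot L^2(M) \; , \quad (a \ot m)(\xi_0 \ot \xi_1 \ot \xi_2)(a' \ot m') = a \xi_0 a' \ot m \xi_1 \ot \xi_2 m' \; .$$
We call an $\cM$-bimodule $\cK$ \emph{tempered} if
\begin{equation}\label{eq.tempered}
\|\pi_\cK(T)\| \leq \|\pi_\cC(T)\| \quad\text{for all}\quad T \in (N \otalg M) \otalg (N \otalg M)\op \; .
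\end{equation}
For $N = \C$, this says that $\cK$ is weakly contained in the coarse $M$-bimodule.

All our results rest on the next proposition. It shows that the obstruction to passing from $j$-divergence to $(j+1)$-divergence is bounded by a coefficient of a tempered bimodule.

\begin{proposition}\label{prop.main}
Let $x_i \in \cU(p\cM p)$ be a $j$-divergent sequence, and let $\cU$ be the group of unitaries in $p \cM p$ that commute with all $x_i$. There are a tempered $\cM$-bimodule $\cK$, vectors $\xi,\xi' \in p \cK p$ and constants $c_R > 0$ with the following properties.
\begin{enumerate}
\item For all $u \in \cU$ and $R > 0$, we have
$\displaystyle \langle u \xi u^* , \xi' \rangle \geq c_R \lim_{i \to \om} \|\Pi_{j+1,R}(u x_i)\|_2^2$.
\item If $v_n \in \cU$ and $\|v_n - p b_n\|_2 \to 0$ for unitaries $b_n \in N$ that commute with $p$, then $\|v_n \xi v_n^* - \xi\| \to 0$.
\end{enumerate}
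\end{proposition}

\begin{proof}
Let $M_r \subset M$ be the reduced C$^*$-crossed product of $B$ by $\Lambda$. Let $\cA \subset \cM$ be the weakly dense C$^*$-algebra generated by $N$ and $M_r$.

\medskip\noindent{\bf Step A.} We cut the limit bimodule according to the regions at infinity.

Let $\cH = L^2(\cM)^\om$ be the Hilbert space ultrapower. All bounded operators on $L^2(\cM)$ act on $\cH$. Consider the vector $x = (x_i)_i \in \cH$ and let $\cH_x$ be the closed linear span of $\cM x \cM$. If $\zeta \in \cH$ is represented by a sequence in the unit ball of $\cM$, then $\|a \zeta\| \leq \|a\|_2$ and $\|\zeta a\| \leq \|a\|_2$ for all $a \in \cM$. So $\cH_x$ is a normal $\cM$-bimodule, in which $\cA x \cA$ is total.

Taking suprema in $B(\cH)$, define the commuting projections
$$Z = \sup_{R > 0} \Pi_{j,R} \quad\text{and}\quad E_\Theta = \sup_{R > 0} \Pi_{C(\Theta,R)} \quad\text{for $\Theta \subset \Delta$ with $|\Theta| = j$.}$$
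They commute with the left and right actions of $N$ and $B$. By \eqref{eq.lipschitz}, their ranges are invariant under left and right multiplication by every $u_s$, $s \in \Lambda$. So $Z$ and $E_\Theta$ are $\cA$-bimodular. Since $(x_i)$ is $j$-divergent, $Zx = 0$. Hence $Z \cH_x = 0$, and $E_\Theta$ maps $\cH_x$ into the $\cA$-subbimodule
$$\cH_\Theta = E_\Theta (1-Z) \cH \; .$$
For $T \geq R$, every $t \in \Lambda$ in $C(\Theta,R) \setminus C(\Theta,R,T)$ belongs to $\Lambda(j,T)$. Therefore,
\begin{equation}\label{eq.far}
\zeta = \Pi_{C(\Theta,R,T)} \zeta \quad\text{for all $\zeta \in \Pi_{C(\Theta,R)}(1-Z)\cH$ and all $T \geq R$.}
\end{equation}
As $R$ varies, these vectors $\zeta$ are dense in $\cH_\Theta$.

\medskip\noindent{\bf Step B.} We construct a left module map and a right module map on each $\cH_\Theta$.

Turn $L^2(M) \ot L^2(H)$ into an $M$-bimodule by
$$(b u_s) (\zeta \ot f) m = b u_s \zeta m \ot \lambda(s) f \quad\text{for $b \in B$, $s \in \Lambda$, $m \in M$.}$$
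Since $\Lambda$ is discrete, $\lambda|_\Lambda$ is a multiple of the regular representation. So this bimodule is a multiple of $L^2(M) \ot_B L^2(M)$. Since $B$ is amenable, it is weakly contained in the coarse $M$-bimodule. It follows that the $\cM$-bimodule
$$\cD = L^2(\cM) \ot L^2(H) = L^2(N) \ot (L^2(M) \ot L^2(H))$$
is tempered. We view the iterated ultrapower $\cL = (\cD^\om)^\om$ as an $\cA$-bimodule only. It satisfies
\begin{equation}\label{eq.tempered-r}
\|\pi_\cL(T)\| \leq \|\pi_\cC(T)\| \quad\text{for all}\quad T \in (N \otalg M_r) \otalg (N \otalg M_r)\op \; .
\end{equation}

Fix $\Theta$ with $|\Theta| = j$ and take $\sigma_n$, $\eta_n$ and $c_R$ from Lemma \ref{lem.geometry}. We may use the same $c_R$ for all $\Theta$. Define isometries $V_n,W_n : L^2(\cM) \to \cD$ by
$$V_n(\zeta u_t) = \zeta u_t \ot \eta_n(t) \; , \quad W_n(\zeta u_t) = \zeta u_t \ot \sigma_n(t) \quad\text{for $\zeta \in L^2(N \ovt B)$, $t \in \Lambda$.}$$
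Both are $(N \ovt B)$-bimodular. For $s \in \Lambda$ and $E \subset H$, we have
\begin{align*}
\|V_n(u_s \Pi_E \zeta) - u_s V_n(\Pi_E \zeta)\| &\leq \|\zeta\| \, \sup_{t \in E} \|\eta_n(st) - \lambda(s)\eta_n(t)\| \; ,\\
\|W_n((\Pi_E \zeta) u_s) - W_n(\Pi_E \zeta) u_s\| &\leq \|\zeta\| \, \sup_{t \in E} \|\sigma_n(ts) - \sigma_n(t)\| \; .
\end{align*}
The operator $W_n^* V_n$ is multiplication by the nonnegative function $t \mapsto \langle \eta_n(t),\sigma_n(t)\rangle$, so that $W_n^* V_n \geq c_R \, \Pi_{C(\Theta,R)}$.

These inequalities remain valid for the ultrapower maps $V_n,W_n : \cH \to \cD^\om$. Define isometries $V_\Theta,W_\Theta : \cH_\Theta \to \cL$ by $V_\Theta \zeta = (V_n \zeta)_n$ and $W_\Theta \zeta = (W_n \zeta)_n$. By \eqref{eq.far} and points 2 and 3 of Lemma \ref{lem.geometry}, we have $V_\Theta(u_s \zeta) = u_s V_\Theta(\zeta)$ and $W_\Theta(\zeta u_s) = W_\Theta(\zeta) u_s$ for a dense set of $\zeta \in \cH_\Theta$, hence for all. So $V_\Theta$ is left $\cA$-modular and right $N$-modular, $W_\Theta$ is right $\cA$-modular, and
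\begin{equation}\label{eq.positive}
\langle V_\Theta \zeta, W_\Theta \zeta \rangle \geq c_R \, \|\Pi_{C(\Theta,R)} \zeta\|^2 \quad\text{for all $\zeta \in \cH_\Theta$ and $R > 0$.}
\end{equation}

\medskip\noindent{\bf Step C.} We pass to the normal part of $\cL$ and prove that it is tempered.

Let $z \in \cA^{**}$ be the central projection with $z \cA^{**} = \cM$. Extend the left and right actions of $\cA$ on $\cL$ normally to $\cA^{**}$, and let $z_\ell$ and $z_r$ be the two images of $z$. These projections commute with each other and with both actions. On $\cL_0 = z_\ell z_r \cL$, the two actions of $\cA$ extend to normal actions of $\cM$. From now on, $\cM$ acts on $\cL_0$ through these normal extensions.

To prove \eqref{eq.tempered} for $\cL_0$, fix $T \in (N \otalg F) \otalg (N \otalg F)\op$, where $F \subset M$ is a finite dimensional operator system. A discrete subgroup of a connected Lie group is exact. So the C$^*$-algebra $M_r$ is exact, and therefore locally reflexive (see \cite[Sections 5.4, 9.4 and 10.2]{BO08}). Since $M$ is a direct summand of $M_r^{**}$, there is a net of completely positive contractions $\psi_\beta : F \to M_r$ with $\psi_\beta(m) \to m$ ultraweakly in $M$ for all $m \in F$. Put
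$$T_{\beta,\beta'} = \bigl((\id \ot \psi_\beta) \ot (\id \ot \psi_{\beta'})\op\bigr)(T) \; .$$
The norm of $\pi_\cC(T)$ is its norm in the minimal tensor product of $B(L^2(N))$, $F$ and $F\op$. Together with \eqref{eq.tempered-r}, this gives
$$\|\pi_{\cL_0}(T_{\beta,\beta'})\| \leq \|\pi_\cC(T_{\beta,\beta'})\| \leq \|\pi_\cC(T)\| \; .$$
By normality, taking the weak limit first in $\beta'$ and then in $\beta$ yields $\|\pi_{\cL_0}(T)\| \leq \|\pi_\cC(T)\|$.

\medskip\noindent{\bf End of the proof.} Let $\cK$ be the direct sum of one copy of $\cL_0$ for each $\Theta \subset \Delta$ with $|\Theta| = j$. It is tempered. Define $V,W : \cH_x \to \cK$ by
$$V \zeta = (z_\ell z_r V_\Theta E_\Theta \zeta)_\Theta \quad\text{and}\quad W \zeta = (z_\ell z_r W_\Theta E_\Theta \zeta)_\Theta \; .$$
Both $\cH_x$ and $\cK$ are normal bimodules and $\cA$ is weakly dense in $\cM$. So $V$ is left $\cM$-modular and right $N$-modular, and $W$ is right $\cM$-modular.

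The left $\cA$-modular map $V_\Theta E_\Theta$ sends the normal module $\cH_x$ into $z_\ell \cL$. Likewise, $W_\Theta E_\Theta$ sends $\cH_x$ into $z_r \cL$. So the projection $z_\ell z_r$ can be omitted when computing $\langle V \zeta, W \zeta\rangle$. By \eqref{eq.bound}, we have $j \leq |\Delta|$, so that $\Lambda(j+1,R)$ is the union of the sets $\Lambda \cap C(\Theta,R)$ with $|\Theta| = j$. Using \eqref{eq.positive}, we find for all $\zeta \in \cH_x$ that
\begin{equation}\label{eq.key}
\langle V \zeta, W \zeta \rangle = \sum_\Theta \langle V_\Theta E_\Theta \zeta, W_\Theta E_\Theta \zeta \rangle \geq c_R \sum_\Theta \|\Pi_{C(\Theta,R)} \zeta\|^2 \geq c_R \, \|\Pi_{j+1,R} \zeta\|^2 \; .
\end{equation}

Put $\xi = V(x) p$ and $\xi' = p W(x)$. Since $px = x = xp$, both vectors belong to $p \cK p$. If $u \in \cU$, then $ux = xu$, so that
$$\langle u \xi u^*, \xi' \rangle = \langle u V(x), W(x) u \rangle = \langle V(ux), W(xu) \rangle = \langle V(ux), W(ux) \rangle \; .$$
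So point~1 follows from \eqref{eq.key}.

In the situation of point~2, we have $v_n \xi = V(x v_n) p$ and $\xi v_n = V(x) v_n$, while $V(x p b_n) p = V(x) b_n p = V(x) p b_n$. Thus,
$$v_n \xi - \xi v_n = V\bigl(x (v_n - p b_n)\bigr) p - V(x) (v_n - p b_n) \; .$$
Both terms tend to zero, because the right actions on $\cH_x$ and $\cK$ are normal.
\end{proof}

We now bring in the lattice $\Gamma < G$. Let $\iota : L(\Gamma) \to M_k(\C) \ot M$ be a nonzero normal $*$-homomorphism, and let $v_\gamma$, $\gamma \in \Gamma$, be the images of the canonical unitaries. Centralizers in $\Gamma$ may be too small for our purpose, so we induce $\iota$ to $G$.

Put $X = G/\Gamma$, with its invariant probability measure $\mu$. Choose a Borel section $\theta : X \to G$ and define the cocycle $c(g,x) = \theta(gx)^{-1} g \, \theta(x) \in \Gamma$. Let $N_0$ be the tracial crossed product of $L^\infty(X)$ by $G$, where $G$ is \emph{viewed as a discrete group}. Denote its canonical unitaries by $d_g$. From now on, $N = N_0 \ot M_k(\C)$, so that $\cM = N_0 \ovt (M_k(\C) \ot M)$. Put $p = 1 \ot \iota(1)$ and
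$$w_g = \sum_{\gamma \in \Gamma} d_g \, 1_{\{x \,\mid\, c(g,x) = \gamma\}} \ot v_\gamma \; .$$
By the cocycle identity, $w : G \to \cU(p \cM p)$ is a group homomorphism. We have $c(g,x) = e$ if and only if $g \theta(x) \in \theta(X)$, and $\theta(X)$ has finite Haar measure. Therefore,
\begin{equation}\label{eq.continuity}
\|w_g - p d_g\|_2^2 \leq 4 \, \mu(\{x \mid c(g,x) \neq e\}) \to 0 \quad\text{when $g \to e$ in $G$.}
\end{equation}

Here is the spectral gap that we play against Proposition \ref{prop.main}.

\begin{lemma}\label{lem.gap}
Assume that $f_+,f_- \in G$ freely generate a discrete free subgroup $F < G$. If $\cK$ is a tempered $\cM$-bimodule and $\zeta \in p \cK p$ satisfies $w_f \zeta w_f^* = \zeta$ for $f = f_\pm$, then $\zeta = 0$.
\end{lemma}

\begin{proof}
We first show that the representation $\rho(f) \xi = w_f \xi w_f^*$ of $F$ on $p \cC p$ is contained in a multiple of the regular representation. We can write $p \cC p = L^2(N_0) \ot \cH_1 \ot \cH_2$, where $\cH_1 = p(\C^k \ot L^2(M))$, the left action is on the first and second legs, and the right action is on the first and third legs. Since $\iota$ is normal, the representation $v$ of $\Gamma$ on $\cH_1$ is contained in a multiple of the regular representation. After enlarging $\rho$, we may thus replace $\cH_1$ by a multiple of $\ell^2(\Gamma)$. Denote by $e_\gamma$, $\gamma \in \Gamma$, its coordinate projections.

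For a Borel set $D \subset G$, define the projection
$$e(D) = \sum_{\gamma \in \Gamma} 1_{\{x \,\mid\, \theta(x) \gamma \in D\}} \ot e_\gamma \ot 1 \; ,$$
where $L^\infty(X)$ acts on $L^2(N_0)$ from the left. This is a spectral measure on $G$ that commutes with the right action. Since $\theta(gx) c(g,x) \gamma = g \theta(x) \gamma$, we have $\rho(f) e(D) \rho(f)^* = e(fD)$. Take for $D$ a Borel fundamental domain of the discrete subgroup $F$. Then the projections $e(fD)$, $f \in F$, are orthogonal and sum to $1$, so that $\rho$ is a multiple of the regular representation.

Put $\Sigma = \{f_+^{\pm 1}, f_-^{\pm 1}\}$. By Kesten's formula, $\|\sum_{f \in \Sigma} \rho(f)\| \leq 2 \sqrt{3}$. Choose projections $q_n \in L^\infty(X)$ increasing to $1$ such that $c(f,\cdot)$ takes only finitely many values on the support of $q_n$, for all $f \in \Sigma$. Then $w_f q_n \in N \otalg M$, and
$$T_n = \sum_{f \in \Sigma} w_f q_n \ot (q_n w_f^*)\op \quad\text{satisfies}\quad \|\pi_\cK(T_n)\| \leq \|\pi_\cC(T_n)\| \leq 2 \sqrt{3} \; .$$
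By normality, $\pi_\cK(T_n) \zeta \to 4 \zeta$. So $\zeta = 0$.
\end{proof}

Put $r = \rk G$ and let $\beta_1,\ldots,\beta_r$ be the simple restricted roots of $G$, in any order. Define commuting elements $a_1,\ldots,a_r$ of the corresponding maximal split torus by $\beta_l(\log a_m) = \delta_{l,m}$. Let $G_l$ be the centralizer of $\{a_1,\ldots,a_l\}$ in $G$, with $G_0 = G$. The next lemma shows that every step down this chain of centralizers gains one root of $H$.

\begin{lemma}\label{lem.step}
Let $1 \leq l \leq r$. If $\cU(p\cM p)$ contains a $j$-divergent sequence that commutes with $w(G_{l-1})$, then it contains a $(j+1)$-divergent sequence that commutes with $w(G_l)$.
\end{lemma}

\begin{proof}
Write $a = a_l \in G_{l-1}$. Choose $X_\pm$ in the root spaces of $\pm \beta_l$ such that $X_+$, $X_-$ and $[X_+,X_-]$ form the standard basis of a subalgebra $\mathfrak{s} \cong \mathfrak{sl}_2(\R)$, see \cite[Proposition 6.52]{Kna02}. Put $f_\pm = \exp(2X_\pm)$. Then $f_\pm \in G_{l-1}$ and
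\begin{equation}\label{eq.contract}
a^{-n} f_+ a^n \to e \; , \quad a^n f_- a^{-n} \to e \quad\text{when $n \to +\infty$.}
\end{equation}
The continuous map $g \mapsto (\Ad g)|_{\mathfrak{s}}$ sends $f_+$ and $f_-$ to the classes in $\PSL_2(\R)$ of $\bigl(\begin{smallmatrix} 1 & 2 \\ 0 & 1 \end{smallmatrix}\bigr)$ and $\bigl(\begin{smallmatrix} 1 & 0 \\ 2 & 1 \end{smallmatrix}\bigr)$. These classes freely generate a discrete free group. So $f_+$ and $f_-$ freely generate a discrete free subgroup of $G$.

Apply Proposition \ref{prop.main} to the given sequence $x_i$, to obtain $\cK$, $\xi$, $\xi'$ and $c_R$. Consider the unitary representation $\rho(g) \zeta = w_g \zeta w_g^*$ of the abstract group $G_{l-1}$ on $p \cK p$. The vectors whose orbit map is continuous for the Lie group topology form a closed invariant subspace $\cK_c$. By \eqref{eq.continuity} and point~2 of Proposition \ref{prop.main}, we have $\xi \in \cK_c$.

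We now use the Mautner argument, in the form of \cite{HM79}. Let $E \in B(\cK_c)$ be the weak limit of $\rho(a^n)$ as $n \to \om$. We have $\rho(f_+) \rho(a^n) = \rho(a^n) \rho(a^{-n} f_+ a^n)$, so \eqref{eq.contract} implies that $\rho(f_+) E = E$. In the same way, $\rho(f_-) E^* = E^*$. The operator $E$ belongs to the abelian von Neumann algebra generated by $\rho(a)$, so the ranges of $E$ and $E^*$ have the same closure. This closure is pointwise fixed by $\rho(f_+)$ and $\rho(f_-)$. By Lemma \ref{lem.gap}, $E = 0$.

Thus $\lim_{n \to \om} \langle \rho(a^n) \xi, \xi' \rangle = 0$, and point~1 of Proposition \ref{prop.main} gives
$$\lim_{n \to \om} \; \lim_{i \to \om} \|\Pi_{j+1,R}(w_{a^n} x_i)\|_2 = 0 \quad\text{for every $R > 0$.}$$
For each integer $R \geq 1$, choose $n$ and $i$ such that $x'_R = w_{a^n} x_i$ satisfies $\|\Pi_{j+1,R}(x'_R)\|_2 < 1/R$. The sequence $(x'_R)$ is $(j+1)$-divergent. It commutes with $w(G_l)$, because $G_l$ is contained in $G_{l-1}$ and commutes with $a$.
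\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.rank}]
The constant sequence $x_i = p$ is $0$-divergent and commutes with $w(G_0)$. Applying Lemma \ref{lem.step} for $l = 1,\ldots,r$, we obtain an $r$-divergent sequence. By \eqref{eq.bound}, $r \leq \rk H$.
\end{proof}

\section{Commuting subalgebras and proof of Theorems \ref{thm.prime} and \ref{thm.solid}}

When $\rk G = \rk H$, the proof of Theorem \ref{thm.rank} uses up all the simple roots of $H$, so that no step can gain two roots. We prove Theorem \ref{thm.prime} by showing that a tensor product decomposition would produce such a step.

\begin{proof}[Proof of Theorem \ref{thm.prime}]
Let $G$ be the ambient simple Lie group and put $r = \rk G \geq 1$. Write $M_0 = L^\infty(Y) \rtimes \Gamma$. By the Borel density theorem, all nontrivial conjugacy classes of $\Gamma$ are infinite. Since the action is ergodic, $L(\Gamma)' \cap M_0 = \C 1$. In particular, $M_0$ is a II$_1$ factor.

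Assume that $M_0 = P \ovt Q$, where $P$ and $Q$ are II$_1$ factors. Put
$$M = M_0 \ovt M_0 = L^\infty(Y \times Y) \rtimes (\Gamma \times \Gamma) \; ,$$
and let $\Phi$ be the automorphism of $M = P \ovt Q \ovt P \ovt Q$ that exchanges the two copies of $Q$. We apply Section \ref{sec.rank} with both Lie groups equal to $G \times G$, with both discrete groups equal to $\Lambda = \Gamma \times \Gamma$, and with $\iota$ the restriction of $\Phi$ to $L(\Gamma \times \Gamma)$. We use a product section for $G/\Gamma \times G/\Gamma$, and we write $c : G \times G/\Gamma \to \Gamma$ for the cocycle of the first factor. We order the $2r$ simple roots so that $a_1 = (a,e)$ with $a \in G$.

We claim that the sequence $x_n = w_{(a^n,e)}$ is $2$-divergent. For every $R > 0$, there is a finite set $\Gamma_R \subset \Gamma$ such that
$$\Lambda(2,R) \subset (\Gamma_R \times \Gamma) \cup (\Gamma \times \Gamma_R) \; .$$
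So it suffices to prove that $\|\Pi_{\{s\} \times \Gamma}(x_n)\|_2 \to 0$ and $\|\Pi_{\Gamma \times \{s\}}(x_n)\|_2 \to 0$ for every $s \in \Gamma$.

Fix $s$ and put $b = E_P(u_s^*)$. Evaluating on elementary tensors in $P \ovt Q$, we see that
$$(\tau \ot \id)\bigl((u_s^* \ot 1) \Phi(m \ot 1)\bigr) = E_Q(bm) \quad\text{for all $m \in M_0$.}$$
Let $\rho$ be the representation of $\Gamma$ by conjugation on $L^2(\langle M_0,e_Q \rangle,\Tr)$, the Hilbert space of the basic construction. Since $\|E_Q(b u_\gamma)\|_2^2 = \Tr(u_\gamma e_Q u_\gamma^* \, b^* e_Q b)$, we get
\begin{equation}\label{eq.induced}
\|\Pi_{\{s\} \times \Gamma}(w_{(g,e)})\|_2^2 = \int_{G/\Gamma} \|E_Q(b u_{c(g,x)})\|_2^2 \, d\mu(x) = \int_{G/\Gamma} \langle \rho(c(g,x)) e_Q , b^* e_Q b \rangle \, d\mu(x) \; .
\end{equation}
As a function of $g$, this is a matrix coefficient of the representation of $G$ induced from $\rho$.

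If $\rho$ had a nonzero invariant vector, we would have $L(\Gamma) \prec_{M_0} Q$ in the sense of \cite[Theorem 2.1]{Pop06}. By \cite[Lemma 3.5]{Vae08}, intertwining passes to relative commutants in the reverse order, so that $P = Q' \cap M_0 \prec_{M_0} L(\Gamma)' \cap M_0 = \C 1$. This is impossible, because $P$ is diffuse. So neither $\rho$ nor the induced representation has a nonzero invariant vector. Since $G$ is simple, the Howe-Moore theorem \cite{HM79} says that \eqref{eq.induced} tends to zero when $g \to \infty$ in $G$. Thus $\|\Pi_{\{s\} \times \Gamma}(x_n)\|_2 \to 0$.

For the second coordinate, we have $(\id \ot \tau)((1 \ot u_s^*)\Phi(m \ot 1)) = E_P(E_Q(u_s^*) m)$. So the same argument, with $P$ and $Q$ exchanged, gives $\|\Pi_{\Gamma \times \{s\}}(x_n)\|_2 \to 0$. This proves the claim.

The sequence $x_n$ commutes with $w_g$ for all $g$ in the centralizer of $a_1$. Applying Lemma \ref{lem.step} for $l = 2,\ldots,2r$, we obtain a $(2r+1)$-divergent sequence. Since $\rk(G \times G) = 2r$, this contradicts \eqref{eq.bound}.
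\end{proof}

In the proof of Theorem \ref{thm.solid}, a convexity argument takes the place of the Mautner argument.

\begin{proof}[Proof of Theorem \ref{thm.solid}]
We use Proposition \ref{prop.main} with $N = \C$. Let $1 \leq l \leq m$ and assume that $x_i \in \cU(pMp)$ is a $j$-divergent sequence commuting with $Q_l,\ldots,Q_m$. We claim that there is a $(j+1)$-divergent sequence commuting with $Q_{l+1},\ldots,Q_m$.

Take $\cK$, $\xi$, $\xi'$ and $c_R$ from Proposition \ref{prop.main}. The $Q_l$-bimodule $p \cK p$ is weakly contained in the coarse $Q_l$-bimodule. Since $Q_l$ has no amenable direct summand, $p\cK p$ has no nonzero $Q_l$-central vector. So the vector of minimal norm in the closed convex hull of $\{u \xi u^* \mid u \in \cU(Q_l)\}$ is zero. The numbers $\langle u \xi u^*,\xi'\rangle$, $u \in \cU(Q_l)$, are nonnegative, and it follows that their infimum is zero. For each integer $R \geq 1$, point~1 of Proposition \ref{prop.main} then provides $u \in \cU(Q_l)$ and $i$ such that $x'_R = u x_i$ satisfies $\|\Pi_{j+1,R}(x'_R)\|_2 < 1/R$. The sequence $(x'_R)$ proves the claim.

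Starting from the constant sequence $p$ and using the claim $m$ times, we find an $m$-divergent sequence. By \eqref{eq.bound}, $m \leq \rk H$.

Finally, assume that $Y$ is a point and that $D = (Q_1 \vee \cdots \vee Q_m)' \cap pMp$ is not atomic. Take a nonzero central projection $q \in D$ such that $Dq$ is diffuse. The algebras $Q_l q$ still have no amenable direct summand. A sequence in $\cU(Dq)$ that tends to zero weakly is $1$-divergent and commutes with all $Q_l q$. Starting from this sequence, the claim produces an $(m+1)$-divergent sequence in $\cU(qMq)$. So $m < \rk H$.
\end{proof}

\section{Questions, comments and examples}

The hypotheses on the two groups in Theorem \ref{thm.rank} are different, and both are needed.

\begin{example}
One cannot merely assume that $\Gamma$ is discrete. Every noncompact semisimple Lie group contains a discrete copy of $\F_2$, while $L(\F_2)$ embeds into $L(\SL_2(\Z))$.

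One cannot drop the discreteness of $\Lambda$ either. The group $\SL_2(\Z[\sqrt{2}])$ is a lattice in $\SL_2(\R) \times \SL_2(\R)$ and a dense subgroup of $\SL_2(\R)$.
\end{example}

Equality of the ranks in Theorem \ref{thm.rank} does not force $G$ and $H$ to be locally isomorphic, as the inclusion $\SL_n(\Z) < \SL_n(\Z[i])$ shows. Our argument counts the simple roots of $H$, but it does not use the angles between them or their multiplicities. Margulis superrigidity suggests a more precise statement.

\begin{question}
In the setting of Theorem \ref{thm.rank}, assume that $G$ is simple and that $\rk G \geq 2$. Does the Lie algebra of $G$ embed into the Lie algebra of $H$?
\end{question}

Theorem \ref{thm.prime} is obviously false for a product of two lattices. Simplicity of $G$ entered the proof through the Howe-Moore theorem. For an irreducible lattice in a product, one would have to deal with vectors in the induced representation of \eqref{eq.induced} that are invariant under one simple factor. We have not done this. When all simple factors have rank one, primeness of the group factor is proven in \cite{DHI19}.

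The bound in Theorem \ref{thm.solid} is attained for $\Lambda = \Sp_{2n}(\Z)$, which has a subgroup isomorphic to $\F_2^n$. For $\Lambda = \SL_n(\Z)$, the block diagonal subgroups give $\lfloor n/2 \rfloor$ commuting nonamenable subfactors, while our upper bound is $n-1$.

\begin{question}
Is $\lfloor n/2 \rfloor$ the largest number of pairwise commuting nonamenable subfactors of $L(\SL_n(\Z))$?
\end{question}

\end{document}
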